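\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Sv}{\Sigma^{\mathrm{vol}}}
\newcommand{\Sa}{\Sigma^{\mathrm{area}}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Optimal growth of Steklov eigenvalues]{Homogenization and the optimal growth of the Steklov eigenvalues of Euclidean domains}
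\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The largest value of the $k$-th Steklov eigenvalue among the bounded Lipschitz domains of $\R^n$ with given boundary area is considered. Colbois, El Soufi and Girouard bounded it by $Ck^{2/n}$, and Girouard and Polterovich asked whether this exponent can be improved. We prove that for $n\geq3$ the optimal exponent is $(n^2-2)/(n(n-1)^2)$, which lies strictly between the Weyl exponent $1/(n-1)$ and $2/n$. If the volume is given instead, the optimal exponent is that of Weyl. If both are given, we determine the supremum up to a dimensional factor for every $k$. The lower bounds come from perforated domains, in which an auxiliary Neumann problem turns integrals over the boundaries of the holes into volume integrals. We then homogenize the eigenvalue counting function along arbitrary sequences of domains. The limit is the sum of a surface energy and a bulk energy, whose coefficients are given by two cell problems. This yields the exact asymptotics of both suprema as $k\to\infty$, and shows that almost optimal domains converge to a ball. Under the area constraint, their boundaries become equidistributed inside this ball.
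\end{abstract}

\maketitle

\section{Introduction and formulation of the problem}

This paper is concerned with the size of the high Steklov eigenvalues of a Euclidean domain of which only the volume, or only the area of the boundary, is known. The extremal domains turn out to develop a microstructure, and the optimal growth is found by homogenization.

Isoperimetric inequalities for the Steklov eigenvalues $\sigma_k$ start with Weinstock \cite{We}, who showed that the disc maximizes $\sigma_1$ among simply connected plane domains of given perimeter. Brock \cite{Br} proved that the ball maximizes $\sigma_1$ at given volume in every dimension. For general $k$, Colbois, El Soufi and Girouard \cite{CEG} obtained for bounded domains $D\subset\R^n$ the estimates
\begin{equation}\label{ceg}
\sigma_k(D)\leq C\,\frac{k^{2/n}\,|D|^{1-2/n}}{|\partial D|},
\qquad
\sigma_k(D)\,|\partial D|^{\frac1{n-1}}\leq C\,k^{2/n},
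\end{equation}
with $C$ depending only on $n$. In the plane the sharp form of \eqref{ceg} is $\sigma_k|\partial D|\leq8\pi k$, due to Girouard, Karpukhin and Lagac\'e \cite{GKL}. For $n\geq3$ the exponent $2/n$ is larger than the exponent $1/(n-1)$ of Weyl's law. It cannot be lowered in the first inequality (see \cite{GL}). Whether it can be lowered in the second one is Open Problem 5 in the survey of Girouard and Polterovich \cite{GP}, where the Weyl exponent is the natural candidate; the question is recalled in \cite{GL}. Bounds compatible with Weyl's law were proved by Provenzano and Stubbe \cite{PS} for $C^2$ domains, but they depend on further geometric data of the boundary. More recently, Vinokurov \cite{Vi} found the sharp constant in the first inequality of \eqref{ceg} for $k=1,2$ and $n\geq7$. Gu and Wan \cite{GW}, improving on Bogosel, Bucur and Giacomini \cite{BBG}, found the optimal growth at given diameter, which is linear in $k$. To our knowledge, $2/n$ has remained the best exponent for arbitrary domains, both at given area and at given volume.

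Little is known about the shape of the optimal domains for large $k$. The computations of Akhmetgaliyev, Kao and Osting \cite{AKO} for plane domains of given volume produce discs with $k$ small ruffles, and suggest that the maximum grows like $1.18\,k$, against $0.89\,k$ for the disc. For the Dirichlet Laplacian in plane domains of given perimeter, convergence of the optimizers to the disc was proved by Bucur and Freitas \cite{BF}. We are not aware of such a result for the Steklov problem at given volume, or at given area in dimension $n\geq 3$.

We now formulate the problem. Let $D\subset\R^n$, $n\geq2$, be a bounded connected open set with Lipschitz boundary and outer normal $\nu$. The Steklov eigenvalues $0=\sigma_0(D)<\sigma_1(D)\leq\sigma_2(D)\leq\cdots$ are the numbers $\sigma$ for which
\begin{equation}\label{steklov}
\left\{
\begin{array}{rll}
\Delta u&=0&\mbox{in } D,\\[2pt]
\dfrac{\partial u}{\partial\nu}&=\sigma u&\mbox{on }\partial D
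\end{array}
\right.
\end{equation}
has a nonzero solution. We study the scale invariant suprema
\[
\Sv_k=\sup_D\ \sigma_k(D)\,|D|^{\frac1n},
\qquad
\Sa_k=\sup_D\ \sigma_k(D)\,|\partial D|^{\frac1{n-1}}.
\]
Our main result, Theorem \ref{main}, states that the limits
\begin{equation}\label{limits}
\lim_{k\to\infty}\frac{\Sv_k}{k^{1/(n-1)}}\quad(n\geq2),
\qquad
\lim_{k\to\infty}\frac{\Sa_k}{k^{\alpha}}\quad(n\geq3),
\qquad\mbox{where }\ \alpha=\frac{n^2-2}{n(n-1)^2},
\end{equation}
exist and are positive and finite. In dimension three $\alpha=7/12$, to be compared with $1/2$ and $2/3$. So the second inequality in \eqref{ceg} can be improved, but it is false with the Weyl exponent. We also prove that every asymptotically maximizing sequence converges in $L^1$ to a ball, after translations and dilations. For $\Sa_k$, the normalized boundary measure converges to the normalized Lebesgue measure of that ball.

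The lower bounds rest on the idea used by Bessaih, Efendiev and Maris \cite{BEM} for the Stokes equation with a stochastic dynamical boundary condition, which they attribute to Cioranescu, Donato and Ene \cite{CDE}. A Neumann problem in the cell rewrites an integral over the boundaries of the holes as an integral over the domain, so that a boundary term reappears in the limit as a bulk term. For the Steklov problem, such limits were obtained by Girouard, Henrot and Lagac\'e \cite{GHL}, and with a variable density of holes in \cite{GL,GKL}. Theorem \ref{perf} below is a one-sided version of their results, and we claim no novelty for it. We apply it with a density of holes that depends on $k$. In a perforated ball whose holes have total area $a$, about $s^{n-1}$ eigenvalues below $s$ come from the outer sphere and about $(sa)^{n/2}$ from the bulk. The exponent $\alpha$ appears when both numbers are of order $k$.

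For the upper bounds one must show that no domain can avoid the cost $s^{n-1}$ of an outer boundary, however irregular it is. We prove that a domain with $k$ eigenvalues below $s$ is contained in a set of perimeter at most $Cks^{1-n}$. The local step is a density estimate of De Giorgi type, close to \cite[Lemma 4.1]{BBG} and to the localized test functions of \cite{GW}. This estimate also provides the compactness needed for \eqref{limits}. There we combine the blow-up method of Fonseca and M\"uller \cite{FM} and concentration-compactness \cite{Li} with a surgery, which turns a piece of an arbitrary domain into a tile that can be repeated periodically.

The plan is the following. Section \ref{s2} contains the notation and two auxiliary lemmas. In Section \ref{s3} we derive the estimates that are uniform in the domain. Section \ref{s4} treats perforated domains and gives in Theorem \ref{twosided} and Corollary \ref{exponents} the optimal orders of growth; the answer to the question of \cite{GP} is complete at that point. The two cell problems are introduced in Section \ref{s5}. In Section \ref{s6} we pass to the limit in the counting function and solve the homogenized problem.

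\section{Preliminaries}\label{s2}

\subsection{Functional setting}

Let $\A$ be the class of nonempty bounded open subsets of $\R^n$ with Lipschitz boundary. A \emph{domain} is a connected element of $\A$. We write $\Hs$ for the $(n-1)$-dimensional Hausdorff measure, with respect to which all boundary integrals are taken, and $|\partial D|=\Hs(\partial D)$. The unit ball is $B$, its volume is $\omega_n$, and
\[
Y=(-\tfrac12,\tfrac12)^n,\qquad Q_r(z)=z+(-r,r)^n,\qquad Q_r=Q_r(0),\qquad \Pi_h=\{x_n<h\}.
\]
The positive constants $c,C$ depend only on $n$, unless another dependence is indicated. For sets of finite perimeter we refer to \cite{AFP}.

The \emph{index} $\ind q$ of a quadratic form $q$ is the largest dimension of a subspace on which $q$ is negative definite. We have $\ind q\leq m$ if and only if $q\geq0$ on the common kernel of $m$ linear functionals. Indeed, $q\geq0$ on the $q$-orthogonal complement of a negative subspace of maximal dimension; in particular the functionals can be taken continuous if $q$ is continuous. It follows that, for linear maps $T_i$,
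\begin{equation}\label{sub}
q(u)\geq\sum_i q_i(T_iu)\ \mbox{ for all }u
\quad\Longrightarrow\quad
\ind q\leq\sum_i\ind q_i .
\end{equation}

For $D\in\A$ and $s>0$ let
\[
q_{D,s}(u)=\int_D|\nabla u|^2-s\int_{\partial D}u^2 .
\]
We denote by $N(D,s)$ its index on $H^1(D)$, and by $N(D,s;U)$ its index on $H^1_0(U)\subset H^1(\R^n)$, where $U\subset\R^n$ is open. Then $1\leq N(D,s)<\infty$, and by the min-max principle
\begin{equation}\label{minmax}
\sigma_k(D)\geq s\quad\Longleftrightarrow\quad N(D,s)\leq k .
\end{equation}
These numbers are invariant under rigid motions, and $N(rD,s/r;rU)=N(D,s;U)$. If $U_i\subset U$ are disjoint open sets, then
\begin{equation}\label{super}
\sum_iN(D,s;U_i)\leq N(D,s;U)\leq N(D,s).
\end{equation}
We fix $p>2$ such that the trace maps $H^1(D)$ into $L^p(\partial D)$ for all $D\in\A$. Recall also that $\int_D|\nabla u|^2+\int_{\partial D}u^2$ is the square of an equivalent norm on $H^1(D)$.

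\subsection{Two auxiliary lemmas}

These lemmas are needed only in Sections \ref{s5} and \ref{s6}. The first one says that a small part of a fixed boundary carries few eigenvalues.

\begin{lemma}\label{small}
Let $P\in\A$, let $s_j\to\infty$, and let $F_j\subset\partial P$ be Borel sets with $\Hs(F_j)\to0$. Then the index of $\int_P|\nabla u|^2-s_j\int_{F_j}u^2$ on $H^1(P)$ is $o(s_j^{n-1})$.
\end{lemma}

\begin{proof}
We use finitely many bi-Lipschitz charts and \eqref{sub}. After multiplying $s_j$ by a constant depending on $P$, we may assume that $P=Y$ and that $F_j$ lies in one face. Fix $\lambda>0$, put $m=\lceil\lambda s_j\rceil$, and consider the $m^{n-1}$ cubes of side $1/m$ in $Y$ adjacent to this face. After rescaling, the form in each of them is bounded below by
\[
\int_Y|\nabla u|^2-\lambda^{-1}\int_{F'}u^2,
\]
where $F'\subset\partial Y$ is the image of the corresponding part of $F_j$. The index of this form is at most $N(Y,1/\lambda)$. If $u$ has mean zero, then $\int_{F'}u^2\leq C\Hs(F')^{1-2/p}\int_Y|\nabla u|^2$. So the index is at most $1$ when $\Hs(F')\leq c(\lambda)$. The numbers $\Hs(F')$ add up to $m^{n-1}\Hs(F_j)$, hence this condition fails for $o(m^{n-1})$ cubes only. By \eqref{sub} the total index is at most $(\lambda^{n-1}+o(1))s_j^{n-1}$, and $\lambda$ is arbitrary.
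\end{proof}

\begin{lemma}\label{smooth}
Let $D\in\A$, $0<s'<s$ and $\delta>0$. There is a set $D'\in\A$ with $C^\infty$ boundary such that $|D'\triangle D|<\delta$ and $N(D',s';U)\leq N(D,s;U)$ for every open set $U$.
\end{lemma}

\begin{proof}
We use the standard outer approximation of a Lipschitz set (\cite[Theorem 1.12]{Ve}, \cite{An}). There are smooth sets $D_m\supset D$ with $|D_m\setminus D|\to0$, and finitely many coordinate cylinders covering $\partial D$ and $\partial D_m$, in each of which $D=\{t<\varphi(y)\}$ and $D_m=\{t<\varphi_m(y)\}$. The functions $\varphi_m$ are uniformly Lipschitz and converge to $\varphi$ uniformly and in every $W^{1,r}$, $r<\infty$.

Let $\xi$ be an element of a subordinate partition of unity near $\partial D$. Then $\int_{\partial D_m}\xi u^2=\int g_m\,u(y,\varphi_m)^2dy$ and $\int_{\partial D}\xi u^2=\int g\,u(y,\varphi)^2dy$, where the $g_m\geq0$ are uniformly bounded and tend to $g$ in every $L^r$, $r<\infty$. For each $\eta>0$,
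\[
u(y,\varphi_m)^2\leq(1+\eta)\,u(y,\varphi)^2+(1+\eta^{-1})\|\varphi_m-\varphi\|_\infty\int_{\varphi}^{\varphi_m}|\partial_tu|^2dt .
\]
Moreover $\int|g_m-g|\,u(y,\varphi)^2dy\leq o(1)\|u\|_{L^p(\partial D)}^2$. Hence there are $\eta_m\to0$ such that
\[
\int_{\partial D_m}u^2\leq(1+\eta_m)\int_{\partial D}u^2+\eta_m\int_{D_m}|\nabla u|^2
\qquad\mbox{for all }u\in H^1(\R^n).
\]
For large $m$ this gives $q_{D_m,s'}\geq(1-s'\eta_m)\,q_{D,s}$, and we take $D'=D_m$.
\end{proof}

\section{Uniform estimates}\label{s3}

The constants in this section do not depend on $D\in\A$. We begin with a dichotomy at the scale $1/s$: where there is no negative direction, $D$ is either absent or almost full.

\begin{lemma}\label{dich}
There is $L=L(n)\geq1$ with the following property. Let $D\in\A$, $s>0$, $\ell=L/s$ and $z\in\R^n$. If $N(D,s;Q_{4\ell}(z))=0$ and $D\cap Q_\ell(z)\neq\emptyset$, then
\[
|Q_{2\ell}(z)\setminus D|\leq\ell^n/2 .
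\]
\end{lemma}

\begin{proof}
By scaling we take $z=0$, $\ell=1$ and $s=L$, so that
\begin{equation}\label{stable}
L\int_{\partial D}\phi^2\leq\int_D|\nabla\phi|^2\qquad\mbox{for all }\phi\in H_0^1(Q_4).
\end{equation}
A cutoff function equal to $1$ on $Q_2$ gives $\Hs(\partial D\cap Q_2)\leq C/L$. By the relative isoperimetric inequality, one of the sets $Q_2\setminus D$ and $Q_2\cap D$ has volume at most $CL^{-n/(n-1)}$. In the first case the conclusion holds for large $L$. We show that the second case is impossible for large $L$.

Let $r_j=1+2^{-j}$ and $v_j=|D\cap Q_{r_j}|$. Take $0\leq\phi\leq1$ equal to $1$ on $Q_{r_{j+1}}$ and to $0$ outside $Q_{r_j}$, with $|\nabla\phi|\leq2^{j+1}$. The Sobolev inequality for the function $\phi^2\mathbf 1_D\in BV(\R^n)$ and \eqref{stable} yield
\[
v_{j+1}^{\frac{n-1}n}\leq C\Big(2\int_D\phi|\nabla\phi|+\int_{\partial D}\phi^2\Big)\leq C4^jv_j .
\]
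Thus $v_{j+1}\leq C_116^jv_j^{1+1/(n-1)}$. If $L$ is large, then $C_1v_0^{1/(n-1)}\leq16^{1-n}$, and by induction $v_j\leq16^{(1-n)j}v_0$. Hence $|D\cap Q_1|=0$. Since $D$ is open, this contradicts $D\cap Q_1\neq\emptyset$.
\end{proof}

From now on $\ell=L/s$. For $z\in\ell\Z^n$ let $K_z$ be the closed cell $z+\ell\,\overline Y$. We call $z$ \emph{occupied} if $K_z\cap D\neq\emptyset$, and \emph{unstable} if $N(D,s;Q_{4\ell}(z))\geq1$. The cubes $Q_{4\ell}(z)$ can be divided into $8^n$ families of disjoint cubes. So by \eqref{super}
\begin{equation}\label{unstable}
\#\{z\mbox{ unstable}:\ Q_{4\ell}(z)\subset U\}\leq8^nN(D,s;U).
\end{equation}
By Lemma \ref{dich}, if $z$ is occupied and not unstable, then $D$ fills at least half of $K_z$ and of every neighboring cell. We denote by $D^\sharp\supset D$ the union of the occupied cells.

\begin{theorem}\label{envelope}
For every $D\in\A$ and $s>0$,
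\begin{equation}\label{per}
|D|^{\frac{n-1}n}\leq|D^\sharp|^{\frac{n-1}n}\leq C\Per(D^\sharp)\leq Cs^{1-n}N(D,s),
\end{equation}
and
\begin{equation}\label{diff}
|D^\sharp\setminus D|\leq Cs^{-n}N(D,s)+Cs^{-1}|\partial D| .
\end{equation}
\end{theorem}

\begin{proof}
Each face of a cell which lies in $\partial D^\sharp$ separates an occupied cell from one that is not occupied. The occupied one must then be unstable. By \eqref{unstable}, $\Per(D^\sharp)\leq2n\,\ell^{n-1}8^nN(D,s)$, and the isoperimetric inequality gives \eqref{per}.

The unstable cells have total volume at most $8^n\ell^nN(D,s)$. Every other occupied cell is at least half filled, so the relative isoperimetric inequality gives $|K_z\setminus D|\leq C\ell\,\Hs(\partial D\cap\operatorname{int}K_z)$. Summing over the cells proves \eqref{diff}.
\end{proof}

The next lemma is a localized form of the first inequality in \eqref{ceg}, and its proof follows \cite{CEG}. We write $F^\rho$ for the open $\rho$-neighborhood of a set $F$.

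\begin{lemma}\label{local}
For every $D\in\A$, $s>0$, $\rho>0$ and every Borel set $F\subset\R^n$,
\begin{equation}\label{loc}
s\,\Hs(\partial D\cap F)\leq CN(D,s)^{\frac2n}\,|D\cap F^\rho|^{1-\frac2n}+C\rho^{-2}|D| .
\end{equation}
In particular, $s|\partial D|\leq CN(D,s)^{2/n}|D|^{1-2/n}$.
\end{lemma}

\begin{proof}
We use the following theorem of Grigor'yan, Netrusov and Yau \cite[Theorem 1.1]{GNY}. Given a finite non-atomic Radon measure $\mu$ on $\R^n$ and $m\geq1$, there are $m$ annuli $A_i=\{r_i\leq|x-x_i|<R_i\}$ with $\mu(A_i)\geq c\mu(\R^n)/m$, such that the annuli $2A_i=\{r_i/2\leq|x-x_i|<2R_i\}$ are disjoint.

Let $\mu$ be the restriction of $\Hs$ to $\partial D\cap F$, and $m=2N(D,s)$. There are radial Lipschitz functions $0\leq f_i\leq1$, equal to $1$ on $A_i$ and to $0$ outside $2A_i$, with $\int_{\R^n}|\nabla f_i|^n\leq C$. Put $g_i=f_i\,(1-\dist(\cdot,F)/\rho)_+$. These functions are $q_{D,s}$-orthogonal, so $q_{D,s}(g_i)\geq0$ for at least $m/2$ of them. Using H\"older's inequality twice, we get
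\begin{align*}
\frac c2\,s\,\mu(\R^n)\leq\sum_{i=1}^m\int_D|\nabla g_i|^2
&\leq C\sum_{i=1}^m|D\cap F^\rho\cap2A_i|^{1-\frac2n}+2\rho^{-2}|D|\\
&\leq Cm^{\frac2n}|D\cap F^\rho|^{1-\frac2n}+2\rho^{-2}|D| .
\end{align*}
For the last assertion take $F=\R^n$ and let $\rho\to\infty$.
\end{proof}

\begin{cor}\label{upper}
For every domain $D\subset\R^n$, $n\geq2$, and every $k\geq1$,
\[
\sigma_k(D)\,|D|^{\frac1n}\leq Ck^{\frac1{n-1}},
\qquad
\sigma_k(D)\,|\partial D|^{\frac1{n-1}}\leq Ck^{\alpha}.
\]
\end{cor}

\begin{proof}
For $s=\sigma_k(D)$ we have $N(D,s)\leq k$. By \eqref{per}, $s^n|D|\leq Ck^{n/(n-1)}$. Lemma \ref{local} then gives
\[
s^{n-1}|\partial D|\leq Ck^{\frac2n}(s^n|D|)^{1-\frac2n}\leq Ck^{\frac2n+\frac{n-2}{n-1}}=Ck^{(n-1)\alpha}.\qedhere
\]
\end{proof}

\section{The perforated domain}\label{s4}

In this section $n\geq3$. We fix a domain $D$ and a continuous function $V\geq0$ with compact support in $D$. In the construction and in the next two proofs, constants may depend on $D$ and $V$.

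Let $\e>0$ and $t_\e\in[0,1]$. For $z\in\e\Z^n$ let $O_z$ be the open ball, possibly empty, with center $z$ and radius $r_z$ determined by
\[
|\partial O_z|=t_\e\int_{z+\e Y}V .
\]
Then $r_z\leq C\e^{n/(n-1)}$. So for small $\e$ we have $2r_z<\e/2$, and the cell $z+\e Y$ of a nonempty hole is compactly contained in $D$. We set
\[
O^\e=\bigcup_zO_z,\qquad D^\e=D\setminus\overline{O^\e}.
\]
The set $D^\e$ is a domain, and
\begin{equation}\label{geom}
|\partial D^\e|=|\partial D|+t_\e\int_DV,
\qquad
|O^\e|\leq\max_zr_z\int_DV\longrightarrow0 .
\end{equation}

\begin{lemma}\label{btb}
If $t_\e\to t$ and $u^\e\rightharpoonup u$ weakly in $H^1(D)$ along a sequence $\e\to0$, then
\[
\int_{\partial O^\e}(u^\e)^2\longrightarrow t\int_DVu^2 .
\]
\end{lemma}

\begin{proof}
As in \cite{BEM,CDE}, we pass from the surface to the volume by a Neumann problem. For each nonempty hole let $T_z=\{r_z<|x-z|<\e/2\}$, and let $w_z$ solve
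\begin{equation}\label{neumann}
\left\{
\begin{array}{rll}
\Delta w_z&=|\partial O_z|/|T_z|&\mbox{in }T_z,\\[2pt]
\partial w_z/\partial\nu&=1&\mbox{on }\partial O_z,\\[2pt]
\partial w_z/\partial\nu&=0&\mbox{on }\{|x-z|=\e/2\}.
\end{array}
\right.
\end{equation}
The solution is radial, and the divergence theorem gives $|\nabla w_z|\leq(r_z/|x-z|)^{n-1}$. Since $n\geq3$, it follows that $\int_{T_z}|\nabla w_z|^n\leq Cr_z^n$. Put $V^\e=\sum_z\mathbf 1_{T_z}\Delta w_z$ and $X^\e=\sum_z\mathbf 1_{T_z}\nabla w_z$. By Green's formula,
\[
\int_{\partial O^\e}(u^\e)^2=\int_DV^\e(u^\e)^2+2\int_Du^\e\,X^\e\cdot\nabla u^\e .
\]
We have $\|X^\e\|_{L^n}^n\leq C|O^\e|\to0$, and $u^\e$ is bounded in $L^{2n/(n-2)}(D)$. So the last integral tends to $0$. The functions $V^\e\geq0$ are uniformly bounded and have the same integral as $t_\e V$ over each cell. Hence $V^\e\to tV$ weakly$^*$ in $L^\infty(D)$. Since $(u^\e)^2\to u^2$ in $L^1(D)$, the lemma follows.
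\end{proof}

\begin{theorem}\label{perf}
Assume that the form $q(u)=q_{D,s}(u)-s\int_DVu^2$ has index at most $k$ on $H^1(D)$. Then, for any choice of $t_\e\in[0,1]$,
\[
\liminf_{\e\to0}\sigma_k(D^\e)\geq s .
\]
\end{theorem}

\begin{proof}
Let $X\subset H^1(D)$ be a closed subspace of codimension at most $k$ on which $q\geq0$. Fix a bounded linear extension operator from $H^1(2B\setminus\overline B)$ to $H^1(2B)$ which preserves constants, and rescale it to each hole. By Poincar\'e's inequality we get linear extension operators $E^\e:H^1(D^\e)\to H^1(D)$ with $\int_D|\nabla E^\e u|^2\leq C\int_{D^\e}|\nabla u|^2$.

Suppose that $\sigma_k(D^\e)\leq s'<s$ along a sequence $\e\to0$. The span of the first $k+1$ eigenfunctions contains a function whose extension $u^\e$ satisfies
\[
u^\e\in X,\qquad\int_{\partial D^\e}(u^\e)^2=1,\qquad\int_{D^\e}|\nabla u^\e|^2\leq s' .
\]
Then $u^\e$ is bounded in $H^1(D)$. Along a subsequence, $u^\e\rightharpoonup u\in X$ and $t_\e\to t\leq1$. As $|O^\e|\to0$, also $\mathbf 1_{D^\e}\nabla u^\e\rightharpoonup\nabla u$ in $L^2$, so $\int_D|\nabla u|^2\leq s'$. By Lemma \ref{btb} and the compactness of the trace on $\partial D$, we have $\int_{\partial D}u^2+t\int_DVu^2=1$. Therefore $q(u)\leq s'-s<0$, a contradiction.
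\end{proof}

We can now determine the order of the largest eigenvalue when both the volume and the area are given.

\begin{theorem}\label{twosided}
Let $n\geq3$, $k\geq1$, $v>0$ and $a\geq n\omega_n^{1/n}v^{(n-1)/n}$, and put
\[
m_k(v,a)=\min\Big\{\frac{k^{1/(n-1)}}{v^{1/n}},\ \frac{k^{2/n}\,v^{1-2/n}}{a}\Big\}.
\]
Then, with constants depending only on $n$,
\[
c\,m_k(v,a)\leq\sup\{\sigma_k(D):\ |D|=v,\ |\partial D|=a\}\leq C\,m_k(v,a).
\]
The lower bound is achieved by a ball with finitely many spherical holes.
\end{theorem}

\begin{proof}
The upper bound follows from Corollary \ref{upper} and Lemma \ref{local}. For the lower bound we may assume that $v=\omega_n$, so that $a\geq|\partial B|$. Fix $\psi\in C_c(B)$ with $\psi\geq0$ and $\int\psi=1$, and take
\[
D=B,\qquad V=a\psi,\qquad s=c_0\min\{k^{1/(n-1)},\,k^{2/n}/a\},
\]
with a small constant $c_0=c_0(n)$. The form $q$ of Theorem \ref{perf} satisfies
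\[
2q(u)\geq q_{B,2s}(u)+\Big(\int_B|\nabla u|^2-2sa\|\psi\|_\infty\int_Bu^2\Big).
\]
By Weyl's law, the $j$-th Steklov and Neumann eigenvalues of $B$ are at least $cj^{1/(n-1)}$ and $cj^{2/n}$. Hence \eqref{sub} gives
\[
\ind q\leq2+Cs^{n-1}+C(sa)^{n/2}\leq2+k/4 .
\]
Since the index is an integer, it is at most $k$ when $k\geq2$. When $k=1$, the trace and Poincar\'e inequalities show that $q(u)\geq(1-Cc_0)\int_B|\nabla u|^2\geq0$ if $u$ has mean zero, so again $\ind q\leq k$.

For each small $\e$, the ratio $|\partial D^\e|/|D^\e|^{(n-1)/n}$ depends continuously on $t_\e$. It is at most $a/v^{(n-1)/n}$ for $t_\e=0$, and at least this number for $t_\e=1$. We choose $t_\e$ so that equality holds. By \eqref{geom}, a dilation with ratio tending to $1$ gives $D^\e$ the volume $v$ and the area $a$. By Theorem \ref{perf}, its $k$-th eigenvalue is at least $s/2$ for small $\e$.
\end{proof}

\begin{cor}\label{exponents}
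For $n\geq3$ and every $k\geq1$,
\[
c\,k^{\frac1{n-1}}\leq\Sv_k\leq Ck^{\frac1{n-1}},
\qquad
c\,k^{\alpha}\leq\Sa_k\leq Ck^{\alpha}.
\]
\end{cor}

\begin{proof}
The upper bounds are Corollary \ref{upper}. In Theorem \ref{twosided} take $v=\omega_n$ and $a=n\omega_nk^{\frac{n-2}{n(n-1)}}$. Then $m_k(v,a)\geq ck^{1/(n-1)}$. This gives both lower bounds, because $\alpha=\frac1{n-1}+\frac{n-2}{n(n-1)^2}$.
\end{proof}

\section{The cell problems}\label{s5}

To obtain the limits \eqref{limits} we need the least number of eigenvalues produced by a unit of outer surface, and by a unit of bulk.

\begin{definition}\label{cells}
A \emph{profile} of height $h\in(-\frac12,\frac12)$ is an open set $G\supset\Pi_h$ with Lipschitz boundary such that $G\setminus\Pi_h$ is contained in a compact subset of $Y$. Let $M(G,s)$ be the index of $\int_{G\cap Y}|\nabla u|^2-s\int_{\partial G\cap Y}u^2$ on $H^1(G\cap Y)$. For $V\in C_c(Y)$ let $M(V)$ be the index of $\int_Y(|\nabla u|^2-Vu^2)$ on $H^1(Y)$. We define
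\begin{equation}\label{consts}
\theta=\inf_{G,\ s>0}\frac{M(G,s)}{s^{n-1}}\quad(n\geq2),
\qquad
\gamma=\inf_{V\geq0,\ V\neq0}\frac{M(V)}{\big(\int_YV\big)^{n/2}}\quad(n\geq3).
\end{equation}
\end{definition}

Both constants are finite. We will see in Corollary \ref{positive} that they are positive. The next two lemmas show that they bound the local index of arbitrary sets from below.

\subsection{The bulk constant}

\begin{lemma}\label{bulk}
Let $n\geq3$, let $Q$ be an open cube, let $\zeta\in C_c(Q)$ with $0\leq\zeta\leq1$, and let $\eta>0$. For all $D\in\A$ and $s>0$,
\[
\gamma\,|Q|^{1-\frac n2}\Big(\frac{s}{1+3\eta}\int_{\partial D}\zeta\Big)^{\frac n2}\leq N(D,s;Q)+C(Q,\zeta,\eta).
\]
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(Q)$ with $0\leq\chi\leq1$ and $\chi=1$ near $\supp\zeta$. For $u\in H^1(Q)$,
\[
q_{D,s}(\chi u)\leq(1+\eta)\int_Q|\nabla u|^2+C_1\int_Qu^2-s\int_{\partial D}\zeta u^2,
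\]
where $C_1$ depends only on $\chi$ and $\eta$. Let $V$ be the convolution of the measure $s\zeta\,\Hs|_{\partial D}$ with a standard mollifier of radius $\delta$. For small $\delta$ we have $V\in C_c(Q)$ and $\int V=s\int_{\partial D}\zeta$. The trace maps $H^{3/4}(\R^n)$ into $L^2(\partial D)$, so for $|y|\leq\delta$
\[
\|(\chi u)(\cdot+y)-\chi u\|_{L^2(\partial D)}\leq C(D,\chi)\,\delta^{1/4}\|u\|_{H^1(Q)} .
\]
If $\delta$ is small enough, depending on $D$ and $s$, it follows that $\int_QVu^2\leq s\int_{\partial D}\zeta u^2+\eta\|u\|_{H^1(Q)}^2$ for all $u$. Therefore
\[
(1+3\eta)\int_Q|\nabla u|^2-\int_QVu^2\geq q_{D,s}(\chi u)+\Big(\eta\int_Q|\nabla u|^2-(C_1+\eta)\int_Qu^2\Big).
\]
The last form has a finite index which does not depend on $D$ or $s$. After rescaling $Q$ to $Y$, \eqref{consts} shows that the index of the left side is at least $\gamma|Q|^{1-n/2}\big((1+3\eta)^{-1}\int V\big)^{n/2}$. We conclude by \eqref{sub}.
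\end{proof}

\subsection{The surface constant}

\begin{lemma}\label{surface}
Let $n\geq2$. If $s_j\to\infty$, $D_j\in\A$ and $|(D_j\triangle\Pi_0)\cap Y|\to0$, then
\[
\liminf_{j\to\infty}s_j^{1-n}N(D_j,s_j;Y)\geq\theta .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{smooth}, applied with $s'=(1-1/j)s_j$, we may assume that $D_j$ is smooth. We may also assume that the lower limit is a finite limit. We omit the index $j$ and put
\[
\delta=|(D\triangle\Pi_0)\cap Y|,\qquad\tau=\delta^{1/2}+s^{-1/4},\qquad\ell=L/s .
\]
Then $\tau$, $\delta/\tau$ and $\ell/\tau$ tend to $0$, and we consider only large $j$. We will cut $D$ along the boundary of a slightly smaller cube, cover the cut by small balls, and fill in the lower part.

\emph{Step 1: choice of the cut.}
For $\rho\in\ell\Z\cap[\frac12-2\tau,\frac12-\tau]$, let $J_\rho$ be the set of occupied $z\in\ell\Z^n$ with $|z|_\infty=\rho$ and $z_n\geq-3\tau$. At most $C\tau\ell^{1-n}$ points of $J_\rho$ have $z_n\leq0$. If $z\in J_\rho$ and $z_n>0$, then $K_z\subset Y\setminus\Pi_0$ and $Q_{4\ell}(z)\subset Y$. Such a point is either unstable or satisfies $|K_z\cap D|\geq\ell^n/2$. By \eqref{unstable}, the number of these points for all $\rho$ together is at most $8^nN(D,s;Y)+2\delta\ell^{-n}$. There are at least $\tau/(2\ell)$ values of $\rho$, so we can fix one for which $J=J_\rho$ satisfies
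\begin{equation}\label{few}
\#J\leq C\tau\ell^{1-n}+\frac{2\ell}{\tau}\big(8^nN(D,s;Y)+2\delta\ell^{-n}\big)=o(s^{n-1}).
\end{equation}

\emph{Step 2: construction of a profile.}
Since $\delta\leq\tau^2$, the theorems of Fubini and Sard give $h\in(-\tau,0)$ such that $\Hs((\partial\Pi_h\cap Y)\setminus D)\leq2\tau$ and $\partial\Pi_h$ is transversal to $\partial D$. For $z\in J$ let $B_z$ be an open ball with center $z$ and radius in $(n\ell,2n\ell)$. It contains $K_z$ and is compactly contained in $Y$. We choose the radii one after another by Sard's theorem, so that each sphere is transversal to all the intersections of the hypersurfaces already present. Then at every point, the normals to those of the hypersurfaces $\partial D$, $\partial\Pi_h$, $\partial B_z$ which pass through it are linearly independent.

Let $S=\bigcup_{z\in J}B_z$. We have
\begin{equation}\label{cover}
\overline D\cap\{\rho-\ell/4\leq|x|_\infty\leq\rho,\ x_n\geq-2\tau\}\subset S .
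\end{equation}
Indeed, all points of $D$ close enough to a point of the set on the left lie in cells $K_z$ with $z\in J$, and the union of these cells is a closed subset of $S$. Define
\[
G=\Pi_h\cup(D\cap Q_\rho)\cup S .
\]
By \eqref{cover}, $\partial G$ does not meet $\overline D\cap\partial Q_\rho$. So near each of its boundary points, $G$ is a union of smooth sets $\{f_i<0\}$ with linearly independent gradients. There is a direction along which all the $f_i$ have positive derivative, and $G$ is a Lipschitz subgraph in this direction. Thus $G$ is a profile of height $h$. Moreover
\[
\partial G\cap Y\subset F\cup\Gamma\cup\bigcup_{z\in J}\partial B_z,
\]
where
\[
F=(\partial\Pi_h\cap Y)\setminus(D\cap Q_\rho),\qquad\Gamma=(\partial D\cap Q_\rho)\setminus(\Pi_h\cup S),\qquad \Hs(F)\leq C\tau .
\]

\emph{Step 3: the index of the profile.}
Let $P=(-\frac12,\frac12)^{n-1}\times(h-\frac14,h)$. This is a translate of a fixed box, and $P\subset G\cap Y$. Let $\chi=\chi_1\chi_2$ be a product of two cutoff functions with values in $[0,1]$. The function $\chi_1$ is supported in $Q_\rho$, equals $1$ on $Q_{\rho-\ell/4}$, and has $|\nabla\chi_1|\leq C/\ell$. The function $\chi_2$ equals $1$ for $x_n\geq-\tau$, vanishes for $x_n\leq-2\tau$, and has $|\nabla\chi_2|\leq C/\tau$. By \eqref{cover},
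\[
\chi=1\ \mbox{ on }\Gamma,
\qquad
|\nabla\chi|^2\leq C\ell^{-2}\mathbf 1_S+C\tau^{-2}\mathbf 1_P\ \mbox{ a.e. in }D .
\]
For $u\in H^1(G\cap Y)$, the product $\chi u$ defines an element of $H^1(D)$ which vanishes outside $Q_\rho$. It has an extension in $H_0^1(Y)$ which depends linearly on $u$.

Fix $\eta>0$. Each point belongs to at most $C_0=C_0(n)$ of the balls $B_z$. Hence
\begin{align*}
(1+4\eta)\int_{G\cap Y}&|\nabla u|^2-s\int_{\partial G\cap Y}u^2\\
\geq{}&q_{D,s}(\chi u)+\sum_{z\in J}\Big(\frac{\eta}{C_0}\int_{B_z}|\nabla u|^2-\frac{C(\eta)}{\ell^2}\int_{B_z}u^2-s\int_{\partial B_z}u^2\Big)\\
&+\Big(\eta\int_P|\nabla u|^2-\frac{C(\eta)}{\tau^2}\int_Pu^2\Big)+\Big(\eta\int_P|\nabla u|^2-s\int_Fu^2\Big).
\end{align*}
After rescaling $B_z$ to $B$, we see that the index of each form in the sum is bounded in terms of $n$ and $\eta$. By \eqref{few} these indices add up to $o(s^{n-1})$. The first form on the last line has index at most $C(\eta)\tau^{-n}\leq C(\eta)s^{n/4}=o(s^{n-1})$, by counting the Neumann eigenvalues of $P$. The last form has index $o(s^{n-1})$ by Lemma \ref{small}. From \eqref{sub} and \eqref{consts} we obtain
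\[
\theta\Big(\frac s{1+4\eta}\Big)^{n-1}\leq M\Big(G,\frac s{1+4\eta}\Big)\leq N(D,s;Y)+o(s^{n-1}).
\]
It remains to let $j\to\infty$ and then $\eta\to0$.
\end{proof}

\section{The homogenized problem}\label{s6}

For a set $E$ of finite volume and perimeter, and a function $\beta\geq0$ which vanishes outside $E$, we define the homogenized functional
\begin{equation}\label{hom}
\F(E,\beta)=\theta\Per(E)+\gamma\int_E\beta^{n/2}dx .
\end{equation}
When $n=2$ we treat only $\Sv_k$. In that case the second term of \eqref{hom}, and all the assertions about $\beta$ below, are to be omitted.

\subsection{Limit of the counting function}

In this subsection we consider sequences $D_j\in\A$ and $s_j\to\infty$ such that
\begin{equation}\label{bounded}
N(D_j,s_j)\leq s_j^{n-1},
\end{equation}
together with the rescaled boundary measures
\[
\mu_j=s_j^{-\frac{n-2}n}\,\Hs|_{\partial D_j}.
\]
Let $D_j^\sharp$ be the union of the occupied cells for $(D_j,s_j)$. Theorem \ref{envelope} and Lemma \ref{local} give
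\begin{equation}\label{apriori}
|D_j^\sharp|+\Per(D_j^\sharp)+\mu_j(\R^n)\leq C,
\qquad
|D_j^\sharp\setminus D_j|\leq C(s_j^{-1}+s_j^{-2/n})\to0,
\end{equation}
and, for all Borel sets $F$ and all $\rho>0$,
\begin{equation}\label{tight}
\mu_j(F)\leq C|D_j\cap F^\rho|^{1-\frac2n}+C\rho^{-2}s_j^{-\frac{2n-2}n}.
\end{equation}
By \eqref{apriori} and compactness in $BV$, any translates of the $D_j$ have a subsequence which converges in $L^1_{\rm loc}$ to a set of finite volume and perimeter.

\begin{lemma}\label{liminf}
Assume \eqref{bounded}, that $D_j\to E$ in $L^1_{\rm loc}$, and that $\mu_j\to\mu$ vaguely. Then $\mu=\beta\,dx$ with $\beta=0$ outside $E$, and
\[
\F(E,\beta)\leq\sup_{R>0}\ \liminf_{j\to\infty}\ s_j^{1-n}N(D_j,s_j;Q_R).
\]
\end{lemma}

\begin{proof}
Let $K$ be compact. We apply \eqref{tight} to the open set $F=K^\rho$, and let $j\to\infty$ and then $\rho\to0$. This gives $\mu(K)\leq C|E\cap K|^{1-2/n}$, which proves the first assertion.

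Denote the right side of the inequality by $\Lambda$, and fix $\eta\in(0,\frac12)$. By Lemma \ref{surface} there is $\delta>0$ such that
\begin{equation}\label{unif}
N(D,s;Y)\geq(1-\eta)\theta s^{n-1}\quad\mbox{whenever }\ s\geq1/\delta\ \mbox{ and }\ |(D\triangle\Pi_0)\cap Y|<\delta .
\end{equation}
For $x$ in the reduced boundary $\partial^*E$, let $\Pi(x)$ be the tangent half-space. Let $Y_r(x)$ be an open cube of side $r$ and center $x$ with two faces parallel to $\partial\Pi(x)$. By De Giorgi's blow-up theorem \cite{AFP}, for all sufficiently small $r<\eta$,
\[
|(E\triangle\Pi(x))\cap Y_r(x)|<\delta r^n,
\qquad
\big|\Hs\big(\partial^*E\cap\overline{Y_r(x)}\big)-r^{n-1}\big|\leq\eta r^{n-1}.
\]
Morse's covering theorem \cite{AFP} says that such a fine cover by centered closed cubes has a disjoint subfamily which covers $\Hs$-almost all of $\partial^*E$. So there are finitely many disjoint cubes $\overline{Y_i}$ of this kind, with sides $r_i$, such that
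\[
\sum_ir_i^{n-1}\geq\frac{1-\eta}{1+\eta}\Per(E),
\qquad
\sum_i|Y_i|\leq2\eta\Per(E).
\]
By \eqref{unif} and scaling, $N(D_j,s_j;Y_i)\geq(1-\eta)\theta(s_jr_i)^{n-1}$ for large $j$.

Let $U_\eta$ be the complement of $\bigcup_i\overline{Y_i}$, and let $Q\subset U_\eta$ be an open cube. We have $(s_j\int_{\partial D_j}\zeta)^{n/2}=s_j^{n-1}(\int\zeta\,d\mu_j)^{n/2}$. So, letting first $j\to\infty$ in Lemma \ref{bulk}, and then letting $\zeta$ increase to $\mathbf 1_Q$ and the parameter of that lemma decrease to $0$, we find
\[
\liminf_{j\to\infty}s_j^{1-n}N(D_j,s_j;Q)\geq\gamma\,|Q|\Big(\frac1{|Q|}\int_Q\beta\Big)^{\frac n2}.
\]
Using \eqref{super}, we add these bounds over the $Y_i$ and over all the open dyadic cubes of side $2^{-m}$ contained in $U_\eta\cap Q_m$. When $m\to\infty$, Lebesgue's differentiation theorem and Fatou's lemma give
\[
\Lambda\geq\frac{(1-\eta)^2}{1+\eta}\,\theta\Per(E)+\gamma\int_{U_\eta}\beta^{n/2}.
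\]
Since $|\R^n\setminus U_\eta|\to0$ as $\eta\to0$, Fatou's lemma completes the proof.
\end{proof}

The sets $D_j$ may split into pieces which move apart. The next theorem shows that neither volume nor area is lost in this process.

\begin{theorem}\label{decomp}
Assume \eqref{bounded}. After passing to a subsequence, there are at most countably many pairs $(E_i,\beta_i)$ and sequences of points $(x_j^i)_j$ such that $D_j-x_j^i\to E_i$ in $L^1_{\rm loc}$ and $\mu_j(\cdot+x_j^i)\to\beta_i\,dx$ vaguely, with $\beta_i=0$ outside $E_i$, and
\[
\lim_{j\to\infty}|D_j|=\sum_i|E_i|,
\qquad
\lim_{j\to\infty}\mu_j(\R^n)=\sum_i\int_{E_i}\beta_i,
\qquad
\sum_i\F(E_i,\beta_i)\leq1 .
\]
\end{theorem}

\begin{proof}
For each $j$, enumerate $\Z^n$ as $z_{j,1},z_{j,2},\dots$ so that the volumes $v_{j,m}=|D_j^\sharp\cap(z_{j,m}+Y)|$ do not increase with $m$. By \eqref{apriori} we have $v_{j,m}\leq C/m$, and by the Sobolev inequality in $BV(Y)$ also $\sum_mv_{j,m}^{(n-1)/n}\leq C$. Therefore
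\begin{equation}\label{tail}
\sum_{m>m_0}v_{j,m}\leq Cm_0^{-1/n}.
\end{equation}
By a diagonal argument we may assume that each difference $z_{j,m}-z_{j,m'}$ is either eventually constant or tends to infinity. The first alternative is an equivalence relation on the indices $m$. We choose one sequence from each class and call it $(x_j^i)_j$. A second diagonal argument and Lemma \ref{liminf} give the limits $(E_i,\beta_i)$.

For finitely many $i$ and fixed $R$, the cubes $Q_R(x_j^i)$ are disjoint when $j$ is large. So Lemma \ref{liminf}, \eqref{super} and \eqref{bounded} give $\sum_i\F(E_i,\beta_i)\leq1$. For the same reason, $\sum_i|E_i|\leq\liminf|D_j|$ and $\sum_i\int\beta_i\leq\liminf\mu_j(\R^n)$.

Let $\eta>0$. By \eqref{tail} there are a finite set $I$ and $R>0$ such that the part of $D_j$ outside $\bigcup_{i\in I}Q_R(x_j^i)$ has volume at most $\eta$ for large $j$. Hence $\limsup|D_j|\leq\sum_i|E_i|+\eta$. Finally, we apply \eqref{tight} with $\rho=1$ to the complement of $\bigcup_{i\in I}Q_{R+1}(x_j^i)$ and obtain
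\[
\limsup_{j\to\infty}\mu_j(\R^n)\leq\sum_i\int\beta_i+C\eta^{1-2/n}.
\]
The theorem follows when $\eta\to0$.
\end{proof}

\subsection{Construction of almost optimal domains}

Conversely, the value of $\F$ can be realized. We cover the boundary of a polytope by copies of a good profile, and we perforate its interior according to a good potential.

\begin{theorem}\label{recovery}
Let $P$ be a bounded open convex polytope and $b\geq0$, with $b=0$ if $n=2$. If $\F(P,b\mathbf 1_P)<1$, then
\[
\liminf_{k\to\infty}\frac{\Sv_k}{k^{1/(n-1)}}\geq|P|^{\frac1n},
\qquad
\liminf_{k\to\infty}\frac{\Sa_k}{k^\alpha}\geq(b|P|)^{\frac1{n-1}} .
\]
\end{theorem}

\begin{proof}
Choose $\eta>0$ such that
\[
\lambda:=(\theta+\eta)|\partial P|+(\gamma+\eta)|P|\,b^{n/2}<1,
\]
where the second term is absent if $b=0$. Choose a profile $G$, of height $h$, and $s_0>0$ with $M(G,s_0)\leq(\theta+\eta)s_0^{n-1}$. For large $k$ put $s=k^{1/(n-1)}$ and $r=s_0/s$.

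On each facet of $P$ we draw a grid of $(n-1)$-dimensional cubes of side $r$, and keep those at distance at least $C(P)r$ from the boundary of the facet. To each of them we attach a congruent copy of $rY$, so that it corresponds to the section $r(Y\cap\partial\Pi_h)$ and the part $r(Y\cap\Pi_h)$ lies on the side of $P$. If $C(P)$ is large, these open cubes are disjoint, and each of them meets $P$ exactly in that part. Let $D'$ be the union of $P$ and the corresponding copies of $r(G\cap Y)$. Then $D'\in\A$. There are at most $|\partial P|r^{1-n}$ cubes, and the part $F$ of $\partial P$ which they do not cover satisfies $\Hs(F)\to0$ as $k\to\infty$.

If $b=0$ we put $W=0$. If $b>0$, choose a nonzero $V_0\in C_c(Y)$, $V_0\geq0$, with integral $m_0$ and $M(V_0)\leq(\gamma+\eta)m_0^{n/2}$. Put
\[
d=(m_0/b)^{1/2}s^{-\frac{n-1}n}.
\]
Consider the cubes $z+dY\subset P$, $z\in d\Z^n$, at distance more than $\sqrt n\,r$ from $\partial P$. They do not meet the boundary cubes, and their number is $(|P|-o(1))d^{-n}\leq|P|d^{-n}$. Let $W(x)=d^{-2}V_0((x-z)/d)$ in each of them, and $W=0$ elsewhere. Then $V=W/s\in C_c(P)$ satisfies
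\[
\int_PV=(b|P|+o(1))\,s^{\frac{n-2}n}.
\]

The form
\[
(1+\eta)\int_{D'}|\nabla u|^2-s\int_{\partial D'}u^2-s\int_{D'}Vu^2
\]
is bounded below by the sum of the rescaled cell forms of $(G,s_0)$ in the boundary cubes, the rescaled cell forms of $V_0$ in the interior cubes, and $\eta\int_P|\nabla u|^2-s\int_Fu^2$. By \eqref{sub} and Lemma \ref{small}, its index is at most
\[
|\partial P|\,r^{1-n}(\theta+\eta)s_0^{n-1}+|P|\,d^{-n}(\gamma+\eta)m_0^{n/2}+o(s^{n-1})=(\lambda+o(1))\,k,
\]
again without the second term if $b=0$. So the index is at most $k$ for large $k$. The same is then true on the component $D$ of $D'$ which contains $P$.

Dropping the term with $V$, we get $\sigma_k(D)\geq s/(1+\eta)$ from \eqref{minmax}. Hence $\Sv_k\geq s|P|^{1/n}/(1+\eta)$. If $b>0$, we perforate $D$ with $t_\e=1$ and let $\e\to0$, for fixed $k$. Theorem \ref{perf} and \eqref{geom} give
\[
\Sa_k\geq\frac s{1+\eta}\Big(\int_PV\Big)^{\frac1{n-1}}=\frac{k^\alpha}{1+\eta}\,(b|P|+o(1))^{\frac1{n-1}} .
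\]
Since $\eta$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\begin{cor}\label{positive}
The constants $\theta$ and $\gamma$ are positive.
\end{cor}

\begin{proof}
If $\theta=0$, Theorem \ref{recovery} applies with $b=0$ and arbitrarily large $P$. If $\gamma=0$, it applies with a fixed small $P$ and arbitrarily large $b$. Both conclusions contradict Corollary \ref{upper}.
\end{proof}

\subsection{The optimal domains}

We set $\kappa=n\omega_n^{1/n}\theta$ and, for $n\geq3$,
\[
t_*=\frac{n(n-2)}{n^2-2},
\qquad
a_*=\Big(\frac{1-t_*}{\gamma}\Big)^{\frac2n}\Big(\frac{t_*}{\kappa}\Big)^{\frac{n-2}{n-1}} .
\]

\begin{theorem}[Asymptotics of the maximal eigenvalues and of the maximizers]\label{main}
\
\begin{enumerate}
\item Let $n\geq2$. Then
\[
\lim_{k\to\infty}k^{-\frac1{n-1}}\,\Sv_k=\kappa^{-\frac1{n-1}} .
\]
If $D_k$ are domains with $|D_k|=\omega_n$ and $\sigma_k(D_k)|D_k|^{1/n}/\Sv_k\to1$, then after translations $|D_k\triangle B|\to0$.

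\item Let $n\geq3$. Then
\[
\lim_{k\to\infty}k^{-\alpha}\,\Sa_k=a_*^{\frac1{n-1}} .
\]
If $D_k$ are domains with $|D_k|=\omega_n$ and $\sigma_k(D_k)|\partial D_k|^{1/(n-1)}/\Sa_k\to1$, then $k^{-\frac{n-2}{n(n-1)}}|\partial D_k|$ converges to a positive constant depending only on $n$. After translations, $|D_k\triangle B|\to0$ and
\[
\frac1{|\partial D_k|}\int_{\partial D_k}\phi\longrightarrow\frac1{|B|}\int_B\phi\,dx
\]
for every bounded continuous function $\phi$ on $\R^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $v>0$ and $a\geq0$ let
\[
f(v,a)=\kappa\,v^{\frac{n-1}n}+\gamma\,a^{\frac n2}v^{1-\frac n2}.
\]
This is the value of $\F$ for a ball of volume $v$ with the constant density $a/v$. We approximate the ball by convex polytopes in Theorem \ref{recovery}, and obtain
\begin{equation}\label{lower}
\liminf_{k\to\infty}k^{-\frac1{n-1}}\Sv_k\geq v^{\frac1n},
\qquad
\liminf_{k\to\infty}k^{-\alpha}\Sa_k\geq a^{\frac1{n-1}}
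\end{equation}
whenever $f(v,a)<1$. Since $f(\lambda v,\lambda a)<f(v,a)$ for $0<\lambda<1$, this also holds when $f(v,a)=1$.

Let us solve the two homogenized problems. Under the constraint $f(v,a)\leq1$, the largest value of $v$ is $v_*=\kappa^{-n/(n-1)}$. With $t=\kappa v^{(n-1)/n}\in(0,1]$, the constraint reads
\[
a\leq\Big(\frac{1-t}\gamma\Big)^{\frac2n}\Big(\frac t\kappa\Big)^{\frac{n-2}{n-1}} .
\]
For $n\geq3$ the right side is largest exactly at $t=t_*$, so the largest value of $a$ is $a_*$. In both problems the maximizing pair $(v,a)$ is unique and satisfies $f(v,a)=1$.

Now let $D_k$ be a sequence as in (1) or as in (2); such sequences exist by the definition of the suprema. Let $\widehat D_k$ be the dilate of $D_k$ with $\sigma_k(\widehat D_k)=s_k:=k^{1/(n-1)}$. By \eqref{minmax}, the pairs $(\widehat D_k,s_k)$ satisfy \eqref{bounded}. If $\mu_k$ are the associated measures, then
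\begin{equation}\label{values}
\sigma_k(D_k)|D_k|^{\frac1n}=k^{\frac1{n-1}}|\widehat D_k|^{\frac1n},
\qquad
\sigma_k(D_k)|\partial D_k|^{\frac1{n-1}}=k^\alpha\mu_k(\R^n)^{\frac1{n-1}} .
\end{equation}
We apply Theorem \ref{decomp} to an arbitrary subsequence, and put $v=\sum_i|E_i|$ and $a=\sum_i\int_{E_i}\beta_i$. By \eqref{lower} and \eqref{values}, we have $v\geq v_*$ in case (1) and $a\geq a_*$ in case (2). In both cases $v>0$. The isoperimetric inequality, the strict concavity of $v\mapsto v^{(n-1)/n}$ and H\"older's inequality give
\[
\theta\sum_i\Per(E_i)\geq\kappa\sum_i|E_i|^{\frac{n-1}n}\geq\kappa\,v^{\frac{n-1}n},
\qquad
\sum_i\int_{E_i}\beta_i^{n/2}\geq a^{\frac n2}v^{1-\frac n2}.
\]
Hence $f(v,a)\leq\sum_i\F(E_i,\beta_i)\leq1$. So $(v,a)$ is the maximizing pair of the corresponding problem, and $f(v,a)=1$. Since $\theta$ and $\gamma$ are positive, all the inequalities above are equalities. Thus exactly one of the sets $E_i$ has positive volume, this set is a ball, and $\beta_i$ is constant on it.

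This ball carries all of the limits of $|\widehat D_k|$ and of $\mu_k(\R^n)$. So the translated sets converge in $L^1(\R^n)$, and the translated measures converge against all bounded continuous functions. The pair $(v,a)$ does not depend on the subsequence, and therefore these convergences hold for the whole sequence, with suitable translations. The two limits now follow from \eqref{values}. The remaining assertions follow by dilating back to volume $\omega_n$, since $|\widehat D_k|\to v$ and $|\partial\widehat D_k|=k^{\frac{n-2}{n(n-1)}}\mu_k(\R^n)$.
\end{proof}

\begin{remark}
\
\begin{enumerate}
\item Under the area constraint a microstructure is unavoidable for $n\geq3$. The isoperimetric ratio of any asymptotically maximizing sequence grows like $k^{\frac{n-2}{n(n-1)}}$, and almost all of the boundary lies in the interior of the limit ball. At the optimum, the surface term accounts for the fraction $t_*$ of $\F$. In dimension three $t_*=3/7$.

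\item Theorem \ref{envelope} controls more than the volume. If $\pi$ is the orthogonal projection onto any hyperplane, then $\Hs(\pi D)\leq\Per(D^\sharp)$. Hence every domain satisfies
\[
\sigma_k(D)\leq C\Big(\frac{k}{\Hs(\pi D)}\Big)^{\frac1{n-1}} .
\]
So the universal bound with the Weyl exponent becomes true when the area of the boundary is replaced by the area of the largest shadow.

\item The constants $\theta$ and $\gamma$ are characterized by \eqref{consts}, but we have not computed them. Weyl's law for the ball and Theorem \ref{main} give $\theta\leq\omega_{n-1}/(2\pi)^{n-1}$. The computations in \cite{AKO} suggest that this inequality is strict for $n=2$, with $1/\kappa$ close to $1.18$. This would be consistent with Theorem \ref{main}, because oscillations of the boundary at the scale $1/\sigma_k$ are not seen in $L^1$.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

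\bibitem{AKO} E. Akhmetgaliyev, C.-Y. Kao and B. Osting, \emph{Computational methods for extremal Steklov problems}, SIAM J. Control Optim. 55 (2017), 1226--1240.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{An} C. A. Antonini, \emph{Smooth approximation of Lipschitz domains, weak curvatures and isocapacitary estimates}, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem{BEM} H. Bessaih, Y. Efendiev and F. Maris, \emph{Homogenization of the evolution Stokes equation in a perforated domain with a stochastic Fourier boundary condition}, Netw. Heterog. Media 10 (2015), 343--367.

\bibitem{BBG} B. Bogosel, D. Bucur and A. Giacomini, \emph{Optimal shapes maximizing the Steklov eigenvalues}, SIAM J. Math. Anal. 49 (2017), 1645--1680.

\bibitem{Br} F. Brock, \emph{An isoperimetric inequality for eigenvalues of the Stekloff problem}, Z. Angew. Math. Mech. 81 (2001), 69--71.

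\bibitem{BF} D. Bucur and P. Freitas, \emph{Asymptotic behaviour of optimal spectral planar domains with fixed perimeter}, J. Math. Phys. 54 (2013), 053504.

\bibitem{CDE} D. Cioranescu, P. Donato and H. I. Ene, \emph{Homogenization of the Stokes problem with non-homogeneous slip boundary conditions}, Math. Methods Appl. Sci. 19 (1996), 857--881.

\bibitem{CEG} B. Colbois, A. El Soufi and A. Girouard, \emph{Isoperimetric control of the Steklov spectrum}, J. Funct. Anal. 261 (2011), 1384--1399.

\bibitem{FM} I. Fonseca and S. M\"uller, \emph{Quasi-convex integrands and lower semicontinuity in $L^1$}, SIAM J. Math. Anal. 23 (1992), 1081--1098.

\bibitem{GHL} A. Girouard, A. Henrot and J. Lagac\'e, \emph{From Steklov to Neumann via homogenisation}, Arch. Ration. Mech. Anal. 239 (2021), 981--1023.

\bibitem{GKL} A. Girouard, M. Karpukhin and J. Lagac\'e, \emph{Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems}, Geom. Funct. Anal. 31 (2021), 513--561.

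\bibitem{GL} A. Girouard and J. Lagac\'e, \emph{Large Steklov eigenvalues via homogenisation on manifolds}, Invent. Math. 226 (2021), 1011--1056.

\bibitem{GP} A. Girouard and I. Polterovich, \emph{Spectral geometry of the Steklov problem}, J. Spectr. Theory 7 (2017), 321--359.

\bibitem{GNY} A. Grigor'yan, Y. Netrusov and S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surveys in Differential Geometry IX, International Press, 2004, 147--217.

\bibitem{GW} P. Gu and Y. Wan, \emph{Isodiametric-type upper bounds for Steklov eigenvalues}, arXiv:2608.30807.

\bibitem{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 1}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 109--145.

\bibitem{PS} L. Provenzano and J. Stubbe, \emph{Weyl-type bounds for Steklov eigenvalues}, J. Spectr. Theory 9 (2019), 349--377.

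\bibitem{Ve} G. Verchota, \emph{Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains}, J. Funct. Anal. 59 (1984), 572--611.

\bibitem{Vi} D. Vinokurov, \emph{Geometric bounds for Steklov and weighted Neumann eigenvalues on Euclidean domains}, arXiv:2604.03418.

\bibitem{We} R. Weinstock, \emph{Inequalities for a classical eigenvalue problem}, J. Rational Mech. Anal. 3 (1954), 745--753.

\end{thebibliography}

\end{document}
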